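\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,a4wide}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\SP}[2]{\langle #1,#2\rangle}
\newcommand{\proof}{\noindent{\sc Proof: }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\begin{document}

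\begin{center}
{\Large Ornstein-Zernike theory for ferromagnets\\[3pt] on arbitrary graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove the separation of masses postulated by Ornstein and Zernike without any translation invariance. For ferromagnets obeying a logarithmic Sobolev inequality, the truncated two-point function equals the Green kernel of an effective Hessian, up to a relative error which is exponentially small in the distance. The off-diagonal entries of this Hessian are non-positive and decay exponentially faster than the correlation. For Ising and $\varphi^4$ models finite susceptibility suffices. We deduce sharp correlation asymptotics for weakly quasi-periodic Ising models at all temperatures above the critical one, and on Gromov hyperbolic graphs.
\end{abstract}

\section{Introduction}

This article concerns the decay of correlations in ferromagnetic spin systems which have no symmetry at all. For translation invariant systems the accepted picture is that of Ornstein and Zernike \cite{OZ}. The correlation solves a renewal equation whose kernel decays at a strictly larger exponential rate than the correlation itself, and its asymptotics then follow by Fourier analysis. This \emph{separation of masses} has been established in perturbative regimes by expansions \cite{PL} and, for real-valued spins, by means of the Witten-Laplacian \cite{BJS,Sj1,Sj2}. Non-perturbative proofs were found by Campanino, Ioffe and Velenik \cite{CIV1,CIV2} for Ising and Potts models above the critical temperature, and by Ott \cite{Ot} for the Ising model in a field. We refer to \cite{OV2} for a survey and to \cite{AK,DG,DM,FH} for recent progress. The non-perturbative proofs rest on the inverse correlation length, a norm on $\RR^d$, and thus on a translation invariant measure. In the related work on walks in random potentials \cite{IV,Zy} the averaged measure takes this role.

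Without translation invariance much less is known. Bach and M{\o}ller \cite{BM} considered weakly coupled real-valued spins at a large inverse temperature $\beta$. They bounded $\beta$ times the correlation from above and below by constant multiples of $(E''(0)^{-1})_{xy}^{1\mp C/\sqrt\beta}$, where $E''(0)$ is the Hessian of the energy at its minimum. Matte \cite{Ma} computed the asymptotics of this Green kernel for slowly varying potentials. Because of the error in the exponent, these results do not determine even the rate of decay at a fixed temperature. They do raise the question whether some \emph{effective} Hessian describes the correlation exactly.

We answer this question affirmatively, for arbitrary graphs, couplings and bounded external fields, and without a small parameter. The essential assumption is a logarithmic Sobolev inequality. By the work of Bauerschmidt and Dagallier \cite{BD1,BD2} it holds for Ising and $\varphi^4$ models whenever the susceptibility is finite. Questions on the large distance behaviour of the correlation are thereby reduced to questions on the Green kernel of a reversible killed random walk. We carry out the remaining analysis in two situations: quasi-periodic couplings on $\ZZ^d$, and arbitrary couplings on hyperbolic graphs.

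The proof of the main theorem uses no geometry. We start from the Helffer-Sj\"ostrand formula \cite{HS,Sj1}, read as a sum over paths as in \cite{NS}. The weight of a path is a matrix element of a product of positivity preserving resolvents. Our main observation is that hypercontractivity forces such a product to forget its remote factors exponentially fast, \emph{uniformly in the path}. The separation of masses then holds path by path. That hypercontractivity yields ground states and spectral gaps for a single positive operator is an old theme \cite{Gr,SH}; see also \cite{Mi,Wu}. Our argument for inhomogeneous products is modelled on the proof of Harris' theorem in \cite{HM}. The conversion of exponentially decaying memory into an exact renewal equation is a variant of the device used in \cite{CFF,OV1}.

Section~\ref{s2} contains the hypotheses and results. In Section~\ref{s3} we derive the path expansion, in Section~\ref{s4} we prove the loss of memory, and in Section~\ref{s5} we construct the effective Hessian. Sections~\ref{s6} and~\ref{s7} treat the two applications. Appendix~\ref{sA} verifies the hypotheses in our examples.

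\section{Hypotheses and main results}\label{s2}

Let $V$ be a finite set and let $J_{xy}=J_{yx}\ge0$, $J_{xx}=0$, for $x,y\in V$. We join $x$ and $y$ by an edge if $J_{xy}>0$, assume that the resulting graph is connected, and denote its distance by $\vr$. The spins $\sigma=(\sigma_x)_{x\in V}$ are distributed according to a probability measure $\mu$ proportional to $e^{-E}$. The temperature is absorbed in $E$. We are interested in
$$
G(x,y):=\mu(\sigma_x\sigma_y)-\mu(\sigma_x)\,\mu(\sigma_y)\,.
$$

\begin{hypothesis}\label{hyp}
There is some $K\ge1$ such that $\sum_yJ_{xy}\le K$, for all $x$, and the following holds.

\smallskip\noindent(i) We are in one of the following two cases.
\begin{itemize}
\item[(I)] $\sigma\in\{\pm1\}^V$ and $E=-\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y-\sum_xh_x\sigma_x$, where $|h_x|\le K$.
\item[(R)] $\sigma\in\RR^V$ and $E=\sum_xD_x(\sigma_x)+\sum_{\{x,y\}}W_{xy}(\sigma_x-\sigma_y)$, where $D_x$ is smooth, $W_{xy}$ is smooth and even, and
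$$
J_{xy}\le W_{xy}''\le KJ_{xy}\,,\qquad D_x''\ge-K\,,\qquad \mu\big(\exp|D_x''(\sigma_x)|^{1+1/K}\big)\le K\,.
$$
\end{itemize}
(ii) $\mu(f^2\log f^2)\le K\sum_x\mu\big((\partial_xf)^2\big)$, whenever $\mu(f^2)=1$. In case (I) we set $\partial_xf:=f|_{\sigma_x=1}-f|_{\sigma_x=-1}$.
\end{hypothesis}

We also admit infinite, locally finite graphs $V$. In this case we assume that $G$ is the pointwise limit of the correlations of finite systems which exhaust $V$, have the couplings $J_{xy}$, and fulfill Hypothesis~\ref{hyp} with one and the same $K$. Unless stated otherwise, $C,c>0$ denote constants depending only on $K$, and $a\asymp b$ means $cb\le a\le Cb$.

\begin{example}\label{ex}
Suppose that $\sum_yJ_{xy}$ is bounded. Consider the Ising model with arbitrary bounded fields, or the $\varphi^4$ model $D_x(s)=gs^4+\nu_xs^2$, $W_{xy}(s)=J_{xy}s^2/2$, with $g>0$ and bounded $\nu_x$. Let $\chi:=\sup_x\sum_y\mu_0(\sigma_x\sigma_y)$, where $\mu_0$ is the same model without external field. Then Hypothesis~\ref{hyp} holds with a constant $K$ depending only on $\chi$ and on the bounds just mentioned, and on $g$; see Appendix~\ref{sA}. In particular, it holds for every nearest neighbour Ising model on $\ZZ^d$ with bounded fields whose couplings satisfy $\sup J_{xy}<J_c$, where $J_c$ is the critical coupling.
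\end{example}

The following theorem is our main result.

\begin{theorem}\label{main}
Assume Hypothesis~\ref{hyp}. Then there is a symmetric matrix $\sH$, with $c\le\sH\le C$ as an operator on $\ell^2(V)$, such that
\begin{equation}\label{green}
G(x,y)\;\le\;(\sH^{-1})_{xy}\;\le\;\big(1+Ce^{-c\vr(x,y)}\big)\,G(x,y)\,,\qquad x,y\in V,
\end{equation}
and
\begin{equation}\label{masses}
c\,J_{xy}\;\le\;-\sH_{xy}\;\le\;C\,e^{-c\vr(x,y)}\,G(x,y)\,,\qquad x\ne y\,.
\end{equation}
\end{theorem}

\proof
Combine Propositions~\ref{paths} and~\ref{memory} with the construction in Section~\ref{s5}.
\qed

\begin{remark}
At large distances $G$ is thus the covariance of a Gaussian ferromagnet. The numbers $-\sH_{xy}$ play the role of the direct correlation function, and the upper bound in (\ref{masses}) is the separation of masses. We do not claim that $\sH$ is unique, nor that $G^{-1}$ has these properties, and our constants degenerate at a critical point. Exponential decay of $G$ alone does not suffice for Ornstein-Zernike behaviour: in the plus phase of the planar Ising model the power law correction is $|x-y|^{-2}$ instead of $|x-y|^{-1/2}$ \cite{MW}.
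\end{remark}

The proof also gives the following inequalities. In zero field the first two are, up to the constants, familiar consequences of the Griffiths and Simon inequalities. Here they hold for truncated correlations in fields of arbitrary signs.

\begin{corollary}\label{cor}
Assume Hypothesis~\ref{hyp}.

\noindent(i) $G(x,z)\,G(z,y)\le C\,G(x,y)$, for all $x,y,z$.

\noindent(ii) If every path from $x$ to $y$ meets $S\subset V$, then $G(x,y)\le C\sum_{z\in S}G(x,z)\,G(z,y)$.

\noindent(iii) If $J_{xy}\ge1/K$ on all edges, then the matrix powers of $G$ satisfy $(G^k)_{xy}\asymp(1+\vr(x,y))^{k-1}G(x,y)$, for $k=2,3$.
\end{corollary}

Next, we turn to quasi-periodic Ising models on $\ZZ^d$, $d\ge2$. Let $\TT^N=\RR^N/\ZZ^N$ and let $\alpha$ be a real $N\times d$ matrix such that, for some $\tau,c_\alpha>0$,
\begin{equation}\label{dioph}
\omega(k):=\mathrm{dist}({}^t\alpha k,\ZZ^d)\ge c_\alpha|k|^{-\tau}\,,\qquad k\in\ZZ^N\setminus\{0\}\,.
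\end{equation}
We fix $j_0,\dots,j_d\in C^\infty(\TT^N,\RR)$ and consider, for $\theta\in\TT^N$, the nearest neighbour model with
$$
J_{x,x+e_i}=J+\ve\,j_i(\theta+\alpha x)\,,\qquad h_x=h+\ve\,j_0(\theta+\alpha x)\,.
$$

\begin{theorem}\label{qp}
Assume (\ref{dioph}) and let $0<J<J_c$, $h\in\RR$. If $|\ve|$ is sufficiently small, then there are a norm $F$ on $\RR^d$, whose unit sphere is smooth and positively curved, and a smooth function $\Psi:S^{d-1}\times\TT^N\to(0,\infty)$ such that, with $v=(y-x)/|y-x|$,
$$
G(x,y)=(1+o(1))\;\frac{\Psi(v,\theta+\alpha x)\,\Psi(-v,\theta+\alpha y)}{|y-x|^{(d-1)/2}}\;e^{-F(y-x)}\,,
$$
as $|y-x|\to\infty$, uniformly in $x$, $y$ and $\theta$.
\end{theorem}

\proof
See Section~\ref{s6}.
\qed

No direction is excluded here and no slow variation is required. For $\ve=0$ we recover the nearest neighbour results of \cite{CIV1} and, for $J<J_c$, of \cite{Ot}. On hyperbolic graphs no regularity of the couplings is needed at all. There the correlation factorizes as it does in one dimension.

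\begin{theorem}\label{hyperb}
Assume Hypothesis~\ref{hyp}, that $J_{xy}\ge1/K$ on all edges, and that the graph is $K$-hyperbolic in the sense of Gromov.

\noindent(i) $G(x,y)\asymp G(x,z)\,G(z,y)$, whenever $z$ lies on a geodesic from $x$ to $y$.

\noindent(ii) If two geodesics $[x,x']$ and $[y,y']$ have distance $n$ from each other, then
$$
\Big|\frac{G(x,y)\,G(x',y')}{G(x,y')\,G(x',y)}-1\Big|\le Ce^{-cn}\,.
$$
In particular, $G(x,y)/G(x',y)$ converges when $y$ tends to a point of the Gromov boundary.
\end{theorem}

\proof
See Section~\ref{s7}.
\qed

\section{A related Witten-Laplacian}\label{s3}

In Sections~\ref{s3} and~\ref{s4} the set $V$ is finite. We first put both cases of Hypothesis~\ref{hyp} into a common form.

\begin{lemma}\label{witten}
There are probability measures $\mu_x$, $x\in V$, and a selfadjoint operator $\Delta=\Delta_0-B$ on $\bigoplus_xL^2(\mu_x)$ with the following properties.

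\noindent(i) $\Delta_0=\bigoplus_x(L_x+Q_x)$. Here $e^{-tL_x}$ is a symmetric Markov semigroup with logarithmic Sobolev constant at most $C$, and $Q_x\ge-C$ is a function with $\mu_x(\exp|Q_x|^{1+c})\le C$.

\noindent(ii) The blocks $B_{xy}=B_{yx}^*$ of $B$ preserve positivity, and $B_{xy}1\asymp J_{xy}$ pointwise.

\noindent(iii) $\Delta\ge c$ and $G(x,y)=\SP{e_x}{\Delta^{-1}e_y}$, where $e_x\in L^2(\mu_x)$ is a constant function, $e_x\asymp1$.
\end{lemma}

\proof
In case (R) we put $\mu_x=\mu$, $\dd f=(\partial_xf)_x$ and $L=\dd^*\dd$. We let $\Delta=L\otimes1+E''$ be the Witten-Laplacian on one-forms. It satisfies $\dd\,e^{-tL}=e^{-t\Delta}\dd$; see \cite{He,Sj1}. Then (i) and (ii) hold with $L_x=L$, $Q_x=E''_{xx}$ and $B_{xy}=W_{xy}''(\sigma_x-\sigma_y)$.

In case (I) we use a discrete Witten-Laplacian, in the spirit of \cite{DiG}. We identify the $k$-dimensional faces of the cube $[-1,1]^V$ with their centres, that is, with the points of $\{-1,0,1\}^V$ having $k$ zeros. The formula for $E$ makes sense there, and we give a face the weight $\sm=e^{-E}/Z$, where $Z$ is the partition function of $\mu$. A $k$-form is a function on the $k$-faces, and we use the scalar product of $\ell^2(\sm)$. With the cubical coboundary $\dd$ we set $L=\dd^*\dd$ on functions and $\Delta=\dd\dd^*+\dd^*\dd$ on one-forms. Then $\dd L=\Delta\dd$.

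Let $F_x$ be the restriction of a one-form $F$ to the edges with a zero at $x$, and let $\sigma^x$ be $\sigma$ with $\sigma_x$ replaced by zero. For a square $\eta$ with zeros at $x$ and $y$, let $F_x^b$ be the value of $F$ on its side $\eta_y=b$, and $F_y^a$ the value on its side $\eta_x=a$, where $a,b=\pm1$. Then
$$
\SP{F}{\Delta F}=\sum_\sigma\frac1{\sm(\sigma)}\Big(\sum_x\sigma_x\,\sm(\sigma^x)F_x(\sigma^x)\Big)^2+\sum_\eta\sm(\eta)\Big(\sum_aaF_y^a-\sum_bbF_x^b\Big)^2.
$$
The terms containing only $F_x$ form $L_x+Q_x$. Here $L_x$ is the operator $L$ of the model with $\sigma_x$ set to zero, and $Q_x=2\cosh(h_x+\sum_yJ_{xy}\sigma_y)$. If $\sigma$ is the corner $(a,b)$ of $\eta$, then $\sm(\sigma^x)\sm(\sigma^y)/\sm(\sigma)=\sm(\eta)e^{-abJ_{xy}}$. Hence the mixed terms give
$$
\SP{F_x}{B_{xy}F_y}=\sum_\eta\sm(\eta)\sum_{a,b}ab\,\big(1-e^{-abJ_{xy}}\big)\,F_x^b\,F_y^a\,,
$$
and $ab(1-e^{-abJ_{xy}})\asymp J_{xy}$. The weights of incident faces are comparable. In particular, the edges in direction $x$ have total weight $\asymp1$, and we normalize their weights to a probability measure $\mu_x$. This proves (ii). The product of $\mu_x$ with a uniformly distributed spin $\sigma_x$ has a density $\asymp1$ with respect to $\mu$. So (i) follows from Hypothesis~\ref{hyp}(ii) and the Holley-Stroock perturbation lemma.

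In both cases we put $e_x=\dd\sigma_x$ and $e=\sum_xe_x$. By Hypothesis~\ref{hyp}(ii), $L$ has a spectral gap $\gamma\ge c$. Since $e$ is exact, $\SP{e}{e^{-t\Delta}e}\le e^{-\gamma t}\|e\|^2$. By (i) and (ii), $e^{-t\Delta}$ preserves positivity. Every bounded form satisfies $|F|\le Me$, for some $M$, whence $\SP{F}{e^{-t\Delta}F}\le M^2e^{-\gamma t}\|e\|^2$. The spectral measure of $F$ is therefore supported in $[\gamma,\infty)$, and $\Delta\ge\gamma$ by density. Finally, $G(x,y)=\SP{\dd\sigma_x}{\dd L^{-1}(\sigma_y-\mu(\sigma_y))}=\SP{e_x}{\Delta^{-1}e_y}$.
\qed

By (ii) and the Schur test we have, for $p=1,2$ and $f\ge0$,
\begin{equation}\label{Bbd}
\|B_{xy}h\|_p\le CJ_{xy}\|h\|_p\,,\qquad\|B_{xy}f\|_1\ge cJ_{xy}\|f\|_1\,,\qquad\|B\|\le C\,.
\end{equation}
By (iii), $L_x+Q_x\ge c$. So $R_x:=(L_x+Q_x)^{-1}$ is bounded and preserves positivity. A path $\pi=(x_0,\dots,x_n)$ is a sequence of successively adjacent vertices, $|\pi|:=n\ge0$ is its length, and
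$$
w(\pi):=\SP{e_{x_0}}{R_{x_0}B_{x_0x_1}R_{x_1}\cdots B_{x_{n-1}x_n}R_{x_n}e_{x_n}}
$$
is its weight. The weight does not change when the path is reversed.

\begin{proposition}\label{paths}
We have $G(x,y)=\sum_{\pi:x\to y}w(\pi)$. The matrix $G_n$ formed by the paths of length $n$ has norm at most $Ce^{-cn}$ on $\ell^2(V)$.
\end{proposition}

\proof
From $\Delta\ge c$ and $\|B\|\le C$ we get $\Delta_0\le C\Delta$, that is, $B\le(1-c)\Delta_0$. Moreover, $|\SP{F}{BF}|\le\SP{|F|}{B|F|}$, and the form of $\Delta_0$ does not increase when $F$ is replaced by $|F|$. Thus $\|\Delta_0^{-1/2}B\Delta_0^{-1/2}\|\le1-c$, and we expand $\Delta^{-1}$ in a Neumann series.
\qed

\section{Products of positive operators}\label{s4}

Let $\mathfrak T$ be the family of all operators $R_x$, $J_{xy}^{-1}R_xB_{xy}$ and $J_{xy}^{-1}B_{xy}R_y$, where $J_{xy}>0$. It is closed under taking adjoints. In each of the spaces $L^2(\mu_x)$ we define
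$$
\cC_\lambda:=\{f\ge0:\;0<\|f\|_2\le\lambda\|f\|_1\}\,,\qquad\lambda\ge1\,.
$$

\begin{lemma}\label{T}
There are $\kappa<1$ and $c_\lambda>0$ such that, for all $T\in\mathfrak T$, $\lambda\ge1$, $h\in L^2$ and $f,g\in\cC_\lambda$,
\begin{align}
\|Th\|_2&\le\frac{C}{\log(e\lambda)}\,\big(\|h\|_2+\lambda\|h\|_1\big)\,,\label{T1}\\
\|Tf\|_1&\ge c\,(\log(e\lambda))^{-\kappa}\,\|f\|_1\,,\label{T2}\\
\SP{g}{Tf}&\ge c_\lambda\,\|f\|_1\|g\|_1\,.\label{T3}
\end{align}
\end{lemma}

\proof
By (\ref{Bbd}) it suffices to treat $T=R_x=\int_0^\infty e^{-t(L_x+Q)}dt$, where $Q=Q_x$. We write $P_t=e^{-tL_x}$.

Let $a=\|h\|_2/\|h\|_1$. Hypercontractivity and H\"older's inequality give
$$
\|P_t|h|\|_2\le\|h\|_{1+e^{-ct}}\le a^{-c\min\{t,1\}}\|h\|_2\,.
$$
For $t\le1$ we use $|e^{-t(L_x+Q)}h|\le CP_t|h|$, and for later times $L_x+Q\ge c$. Integration over $t$ yields $\|R_xh\|_2\le C\|h\|_2/\log(ea)$. This implies (\ref{T1}), both for $a\ge\lambda$ and, since $a/\log(ea)$ is increasing, for $a\le\lambda$.

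Now let $\|f\|_1=\|g\|_1=1$. The Feynman-Kac formula and Jensen's inequality show that
\begin{equation}\label{jensen}
\SP{g}{e^{-t(L_x+Q)}f}\ge m_t\exp\Big(-\frac1{m_t}\int_0^t\SP{P_{t-s}g}{|Q|\,P_sf}\,ds\Big)\,,\qquad m_t:=\SP{g}{P_tf}\,.
\end{equation}
We have $\SP{1}{|Q|P_sf}\le r+\lambda\|Q1_{|Q|>r}\|_2$, for every $r$. By Lemma~\ref{witten}(i) this is at most $C(\log(e\lambda))^\kappa$, with $\kappa=1/(1+c)$, if $r$ is a suitable multiple of $(\log(e\lambda))^\kappa$. So (\ref{jensen}) with $g=1$ gives (\ref{T2}).

Finally, the spectral gap yields $m_t\ge1-\lambda^2e^{-ct}\ge1/2$, for $t\ge t_\lambda$. We take $t_\lambda$ so large that $P_{t_\lambda/2}$ is a contraction from $L^2$ to $L^4$. Then the integrand in (\ref{jensen}) is at most $\lambda^2\|Q\|_4$. Integration over $t\in[t_\lambda,t_\lambda+1]$ proves (\ref{T3}).
\qed

We note two consequences. First, (\ref{T1}) and (\ref{T2}) imply $\|Tf\|_2\le C\lambda(\log(e\lambda))^{\kappa-1}\|Tf\|_1$, for $f\in\cC_\lambda$. Hence we can fix $\lambda_0$ such that $\cC:=\cC_{\lambda_0}$ satisfies
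\begin{equation}\label{cone}
T\cC\subset\cC\,,\qquad\SP{g}{Tf}\asymp\|f\|_1\|g\|_1\,,\qquad T\in\mathfrak T,\;f,g\in\cC\,.
\end{equation}
Secondly, for all $\lambda$ and $\eta>0$ there is some $\delta>0$ such that
\begin{equation}\label{small}
\text{the set }\{Tf<\delta\|f\|_1\}\text{ has measure less than }\eta\,,\qquad T\in\mathfrak T,\;f\in\cC_\lambda\,.
\end{equation}
Otherwise its indicator function would belong to $\cC_{\eta^{-1/2}}$ and contradict (\ref{T3}).

\begin{lemma}\label{contr}
Let $S=T_n\cdots T_1$, $n\ge1$, be a product of composable elements of $\mathfrak T$. Then $\|S\|\le C\SP{1}{S1}$ and, for all $f,f',g,g'\in\cC$,
$$
\Big|\log\frac{\SP{g}{Sf}\,\SP{g'}{Sf'}}{\SP{g'}{Sf}\,\SP{g}{Sf'}}\Big|\le Ce^{-cn}\,.
$$
\end{lemma}

\proof
Applying (\ref{cone}) to the first and to the last factor we see that
\begin{equation}\label{dist}
\SP{g}{Sf}\asymp\|f\|_1\|g\|_1\SP{1}{S1}\,.
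\end{equation}
Put $g_k=T_{k+1}^*\cdots T_n^*g\in\cC$, so that $\|g_k\|_1\asymp\|g_{k+1}\|_1$. Given a real $h_0\in L^2$, we put $h_k=T_k\cdots T_1h_0$ and
$$
\phi_k:=\SP{g_k}{|h_k|}\,,\qquad N_k:=\|g_k\|_1\|h_k\|_2\,.
$$
Positivity shows that $\phi_{k+1}\le\phi_k$.

\emph{Step 1.} Let $k<n$. Using (\ref{small}) for $g_k=T_{k+1}^*g_{k+1}$ with $\eta=\lambda^{-2}$, we get $\|g_k\|_1\|h_k\|_1\le\lambda^{-1}N_k+C_\lambda\phi_k$. We insert this into (\ref{T1}) and fix a large $\lambda$. This gives
\begin{equation}\label{LY}
N_{k+1}\le\tfrac12N_k+C_1\phi_k\,.
\end{equation}
In particular, $N_n\le N_0+2C_1\phi_0\le CN_0$. For $g=1$ this is the asserted bound on $\|S\|$.

\emph{Step 2.} From now on let $h_0=f/\SP{g_0}{f}-f'/\SP{g_0}{f'}$. Then $\phi_0\le2$, and $N_0\le C$ by (\ref{dist}). Moreover, $\SP{g_k}{h_k}=0$, so the positive and negative parts of $h_k$ satisfy $\SP{g_k}{h_k^\pm}=\phi_k/2$. We claim that, for $k\le n-2$,
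\begin{equation}\label{doeblin}
N_k\le4C_1\phi_k\quad\Longrightarrow\quad\phi_{k+1}\le(1-c_1)\phi_k\,.
\end{equation}
We may assume that $\phi_k>0$, and write $T=T_{k+1}$. By (\ref{T1}),
$$
\frac{\phi_k}2=\SP{g_{k+1}}{Th_k^\pm}\le\frac{C}{\log(e\lambda)}\big(N_k+\lambda\|g_k\|_1\|h_k^\pm\|_1\big)\,.
$$
Taking $\lambda$ large we infer that $\|g_k\|_1\|h_k^\pm\|_1\ge c\phi_k$. Consequently, $h_k^\pm\in\cC_{\lambda'}$ with $\lambda'\le C$. By (\ref{small}) each of the three inequalities
$$
Th_k^+\ge c\phi_k/\|g_k\|_1\,,\qquad Th_k^-\ge c\phi_k/\|g_k\|_1\,,\qquad g_{k+1}\ge c\|g_k\|_1
$$
holds outside a set of measure $1/4$. Since $\phi_{k+1}=\phi_k-2\SP{g_{k+1}}{\min\{Th_k^+,Th_k^-\}}$, this proves (\ref{doeblin}).

\emph{Step 3.} Let $\Phi_k=\phi_k+c_1N_k/(2C_1)$ and $k\le n-2$. If $N_k\le4C_1\phi_k$, then (\ref{LY}) and (\ref{doeblin}) give $\Phi_{k+1}\le(1-c_1/2)\Phi_k$. Otherwise $N_{k+1}\le\frac34N_k$, and $N_k\ge c\Phi_k$, so that again $\Phi_{k+1}\le(1-c)\Phi_k$. Thus $N_n\le Ce^{-cn}$, and
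$$
\Big|\frac{\SP{g'}{Sf}}{\SP{g}{Sf}}-\frac{\SP{g'}{Sf'}}{\SP{g}{Sf'}}\Big|=|\SP{g'}{h_n}|\le Ce^{-cn}\,\frac{\|g'\|_1}{\|g\|_1}\,.
$$
By (\ref{dist}) both quotients on the left are comparable to $\|g'\|_1/\|g\|_1$.
\qed

For a path $\pi=(x_0,\dots,x_n)$ we write $\pi_{ij}=(x_i,\dots,x_j)$. If $n\ge2$, we set
$$
U(\pi):=\log\frac{w(\pi)\,w(\pi_{1,n-1})}{w(\pi_{0,n-1})\,w(\pi_{1,n})}\,.
$$

\begin{proposition}\label{memory}
We have $w(x)\asymp1$, $w(x,y)\asymp J_{xy}$, and $|U(\pi)|\le Ce^{-c|\pi|}$, for $|\pi|\ge2$.
\end{proposition}

\proof
The first two statements follow from (\ref{cone}). The operator $R_{x_1}B_{x_1x_2}\cdots R_{x_{n-1}}$ is a positive multiple of a product of $n-1$ elements of $\mathfrak T$. We apply Lemma~\ref{contr} to it, with $f=B_{x_{n-1}x_n}R_{x_n}1$, $g=B_{x_1x_0}R_{x_0}1$ and $f'=g'=1$. All scalar factors cancel.
\qed

\section{The construction of $\sH$}\label{s5}

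From here on we only use Propositions~\ref{paths} and~\ref{memory}, and $V$ may be infinite. In fact, along a subsequence of the exhaustion $w(\pi)$ converges for every path, and both propositions pass to the limit, since the sum over the lengths converges uniformly.

We choose $\vt_k=C_0e^{-c_0k}$, $k\ge2$, such that $|U(\pi)|\le\vt_{|\pi|}/2$, and set
$$
\Theta:=\sum_k\vt_k\,,\qquad r_n:=\sum_k(k-1-n)_+\,\vt_k\,,\qquad g_x:=w(x)\,,\qquad t_{xy}:=e^{-\Theta}\frac{w(x,y)}{\sqrt{g_xg_y}}\,.
$$
Then $0\le r_n\le Ce^{-cn}$. A \emph{bond} of a path of length $n$ is an interval $[i,j]\subset[0,n]$ with integer end points and $j-i\ge2$. Telescoping shows that
\begin{equation}\label{tele}
w(\pi)=\sqrt{g_{x_0}g_{x_n}}\;e^{n\Theta}\prod_{i=1}^nt_{x_{i-1}x_i}\prod_{[i,j]}e^{U(\pi_{ij})}\,.
\end{equation}
We put $u_{ij}:=U(\pi_{ij})+\vt_{j-i}\in[\frac12\vt_{j-i},\frac32\vt_{j-i}]$. Since $\sum_{[i,j]}\vt_{j-i}=n\Theta-r_0+r_n$, we may rewrite (\ref{tele}) as
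\begin{equation}\label{tele2}
e^{r_n}w(\pi)=e^{r_0}\sqrt{g_{x_0}g_{x_n}}\;\prod_{i=1}^nt_{x_{i-1}x_i}\;\sum_{\mathcal B}\prod_{[i,j]\in\mathcal B}(e^{u_{ij}}-1)\,,
\end{equation}
where $\mathcal B$ runs through all sets of bonds. All terms are positive. We say that $[i,j]$ covers the index $k$ if $i<k<j$. For $n\ge1$, let $\Gamma(\pi)$ be the last sum in (\ref{tele2}), restricted to those $\mathcal B$ which cover each of $1,\dots,n-1$.

\begin{lemma}\label{perc}
$\Gamma(\pi)\le Ce^{-c|\pi|}\prod_{[i,j]}e^{u_{ij}}$.
\end{lemma}

\proof
Declare the bonds open independently, with probabilities $1-e^{-u_{ij}}$. Then $\Gamma(\pi)\prod e^{-u_{ij}}$ is the probability that the open bonds cover $1,\dots,n-1$. Call a bond long if its length exceeds $M$, and let $X$ be the total length of the open long bonds. For a large constant $M$, the expectation of $e^{c_0X/2}$ is at most $e^{c_0n/8}$. So $X\le n/2$, except with probability $e^{-c_0n/8}$. In that case we find at least $(n/2-1)/M$ indices, at mutual distances at least $M$, which are not covered by open long bonds. Given the long bonds, each of them stays uncovered with probability at least $\exp(-2\sum_kk\vt_k)$, and these events are independent.
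\qed

\noindent{\sc Proof of Theorem~\ref{main}:} We define the symmetric, non-negative matrix
\begin{equation}\label{deff}
\sff(x,y):=\sum_{\pi:x\to y,\;|\pi|\ge1}\Gamma(\pi)\prod_{i=1}^{|\pi|}t_{x_{i-1}x_i}\,.
\end{equation}
In (\ref{tele2}) we cut the pair $(\pi,\mathcal B)$ at all uncovered indices. Each $u_{ij}$ depends only on $\pi_{ij}$, and arbitrary paths with matching end points can be concatenated. Therefore,
\begin{equation}\label{renewal}
\sum_{\pi:x\to y}e^{r_{|\pi|}}w(\pi)=e^{r_0}\sqrt{g_xg_y}\;\cG(x,y)\,,\qquad\cG:=\sum_{k\ge0}\sff^k\,.
\end{equation}
Every path from $x$ to $y$ has length at least $\vr(x,y)$. So the left side of (\ref{renewal}) lies between $G(x,y)$ and $(1+Ce^{-c\vr(x,y)})G(x,y)$. In particular, $\cG\asymp G$ entrywise and $\|\cG\|\le C$. Since $\sff$ is symmetric and has non-negative entries, this forces $\|\sff\|\le1-c$. Hence
$$
\sH_{xy}:=e^{-r_0}\,\frac{\delta_{xy}-\sff(x,y)}{\sqrt{g_xg_y}}
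$$
satisfies $c\le\sH\le C$ and (\ref{green}). Finally, Lemma~\ref{perc} and (\ref{tele2}) give
\begin{equation}\label{fbd}
t_{xy}\le\sff(x,y)\le C\sum_{\pi:x\to y}e^{-c|\pi|}w(\pi)\le Ce^{-c\vr(x,y)}G(x,y)\,,
\end{equation}
where $t_{xy}:=0$ for non-adjacent vertices. This is (\ref{masses}).
\qed

\noindent{\sc Proof of Corollary~\ref{cor}:} By (\ref{tele}), the concatenation of two paths satisfies $w(\pi\circ\pi')\asymp w(\pi)w(\pi')$. For (i) we split the paths from $x$ to $z$ at their first visit to $z$, use $G(z,z)\le C$, and concatenate the first parts with the paths from $z$ to $y$. For (ii) we split each path at its first visit to $S$. In the same way $(G^k)_{xy}\asymp\sum_{\pi:x\to y}(1+|\pi|)^{k-1}w(\pi)$. If $J_{xy}\ge1/K$ on the edges, then $G(x,y)\ge c^{1+\vr(x,y)}$. By Proposition~\ref{paths} the paths longer than $C(1+\vr(x,y))$ then contribute at most $CG(x,y)$ to this sum, which proves (iii).
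\qed

\section{Quasi-periodic couplings}\label{s6}

In this section the constants may depend on all data of Theorem~\ref{qp}, except $\ve$ and $\theta$. We restrict $\ve$ to an interval on which all couplings lie in a compact subset of $(0,J_c)$. Then all finite volume models with free boundary conditions fulfill Hypothesis~\ref{hyp} with a common $K$. A subscript $0$ on $G$, $w$ or $\sff$ refers to $\ve=0$.

\subsection{Dependence on the parameters}

\begin{lemma}\label{smooth}
For small $|\ve|$, the construction of Section~\ref{s5} can be arranged such that $g_x=g(\theta+\alpha x)$ and $\sff(x,x+z)=\sff(\theta+\alpha x;z)$, where $g$ and $\sff(\cdot\,;z)$ are smooth in $(\ve,\theta)$. Moreover, $\sff(\theta;z)\ge c$, for $|z|\le1$, and all derivatives with respect to $(\ve,\theta)$ satisfy
$$
|\partial^\nu\sff(\theta;z)|\le C_\nu\,e^{-c|z|}\,G_0(0,z)\,,\qquad|\nu|\ge0\,.
$$
\end{lemma}

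\proof
Fix a path $\pi$ of length $n$. Let $V_r$ be the cube of radius $r\ge C(n+1)$ about $x_0$, and let $w^{(r)}$ be the weight of $\pi$ in this volume.

We first claim that $\log w(\pi)$ changes by at most $Ce^{-cr}$ when $V_r$ is replaced by a larger volume. We write each $R_x$ as a time integral. Since $Q_x\ge2$, the integrands have norm at most $e^{-2t}$ on $L^\infty$. So total times exceeding $\eta r$ contribute at most $C^{n+1}e^{-\eta r}$. Each $L_x$ is a nearest neighbour spin flip generator with bounded rates, and $Q_x$ and $B_{xy}$ are local. For small $\eta$ and total times at most $\eta r$, the finite speed of propagation therefore shows the following. Up to an error $C^{n+1}e^{-cr}$, the integrand is the $\mu$-expectation of a function of the spins in $V_{r/2}$ which is bounded by $C^{n+1}$ and does not depend on the volume. By \cite[Theorem~1.1]{DSS}, the difference between the magnetizations under plus and minus boundary conditions is largest in zero field, and there it is exponentially small \cite{ABF}. By the monotone coupling, the laws of the spins in $V_{r/2}$ thus differ by at most $Ce^{-cr}$ in total variation. Since $w(\pi)\ge c^{n+1}$, the claim follows. Hence the infinite volume weights exist and are covariant under translations.

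Next, we change all couplings and fields in $V_r$ by complex numbers of modulus at most $\delta\le cr^{-d}$, keeping the Hilbert spaces fixed. Each factor in $w^{(r)}$, including the density of the measure, changes by at most $Cr^d\delta$ in norm. We expand with respect to the set of changed factors. By Lemma~\ref{contr} each block $S$ of unchanged factors has norm at most $C\SP{1}{S1}$, and $\SP{1}{S'TS1}\asymp\SP{1}{S'1}\SP{1}{S1}$ by (\ref{cone}). So the relative change of $w^{(r)}$ is at most $(1+Cr^d\delta)^{n+2}-1$. This is less than $1/2$ for $\delta=cr^{-d-1}$, and Cauchy's estimates give $|\partial^\nu\log w^{(r)}|\le C_\nu r^{(d+1)|\nu|}$, for $|\nu|\ge1$.

We now use the interpolation inequality $\|\phi\|_{C^m}^2\le C_m\|\phi\|_{C^0}\|\phi\|_{C^{2m}}$ twice. Applied to $\log w^{(r+1)}-\log w^{(r)}$, it shows that $\log w(\pi)$ is smooth, with derivatives bounded polynomially in $n$. Applied to $U(\pi)$, it then gives $|\partial^\nu U(\pi)|\le C_\nu e^{-cn}$ with a rate $c$ independent of $\nu$. We choose $c_0\le c$ in the definition of $\vt_k$. Then the logarithms of all factors $t_{xy}$ and $e^{u_{ij}}-1$ have bounded derivatives. Each term in (\ref{deff}), with $\Gamma$ written out, has at most $(n+1)^2$ such factors. So, as in (\ref{fbd}),
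$$
|\partial^\nu\sff(x,y)|\le C_\nu\sum_{\pi:x\to y}e^{-c|\pi|}w(\pi)\,.
$$
By (\ref{tele}), $w(\pi)\le e^{C|\ve|(n+1)}w_0(\pi)$, which proves the upper bound. The lower bound comes from the paths of lengths one and two.
\qed

By Corollary~\ref{cor}(i), the limit $F_0(z)=-\lim n^{-1}\log G_0(0,nz)$ exists and extends to a norm, and $G_0(0,z)\le Ce^{-F_0(z)}$. Let $\mathcal K_0$ be the dual unit ball of $F_0$. For $p$ in a neighbourhood of $\mathcal K_0$, Lemma~\ref{smooth} shows that $e^{p\cdot z}\sff(\cdot\,;z)$ decays exponentially in $z$, in every $C^m$-norm. The function $\Lambda_0(p)=\sum_ze^{p\cdot z}\sff_0(z)$ is thus smooth there, and $\Lambda_0$ and $\log\Lambda_0$ have positive definite Hessians. The series $\sum_ze^{p\cdot z}\cG_0(0,z)=\sum_k\Lambda_0(p)^k$ converges in the interior of $\mathcal K_0$ and diverges outside $\mathcal K_0$. Hence $\mathcal K_0=\{\Lambda_0\le1\}$.

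\subsection{The eigenvalue equation}

The next lemma is a small divisor problem. For ground states of quasi-periodic Schr\"odinger operators such problems were solved by Kozlov \cite{Ko}.

\begin{lemma}\label{kam}
For $(\ve,p)$ in a neighbourhood of $\{0\}\times\mathcal K_0$ there are $\Lambda(p)=\Lambda(-p)$ and $\psi_p(\theta)>0$, smooth in $(\ve,p,\theta)$, such that $\int\psi_p\psi_{-p}\,d\theta=1$ and
\begin{equation}\label{eigen}
\sum_z\sff(\theta;z)\,e^{p\cdot z}\,\psi_p(\theta+\alpha z)=\Lambda(p)\,\psi_p(\theta)\,.
\end{equation}
\end{lemma}

\proof
We use the Nash-Moser theorem with quadratic error \cite[Part~III, Theorem~3.3.1]{Ha}, which states the following. Let $A(\zeta,u)$ be a smooth tame map between tame Fr\'echet spaces with $A(\zeta_0,u_0)=0$. Suppose that $D_uA\,\mathcal Vk=k+\mathcal Q\{A,k\}$ near $(\zeta_0,u_0)$, where $\mathcal V(\zeta,u)k$ is smooth tame and linear in $k$, and $\mathcal Q(\zeta,u)$ is smooth tame and bilinear. Then $A(\zeta,u)=0$ has a solution depending smoothly on $\zeta$ near $\zeta_0$.

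We write $\nabla_zu(\theta)=u(\theta+\alpha z)-u(\theta)$ and take $\zeta=(\ve,p)$. The unknowns are $u_\pm\in C^\infty(\TT^N)$ and $\Lambda_\pm\in\RR$, and
$$
A_\pm:=\sum_z\sff(\cdot\,;z)\,e^{\pm p\cdot z+\nabla_zu_\pm}-\Lambda_\pm\,.
$$
For $\ve=0$ we have the solution $u_\pm=0$, $\Lambda_\pm=\Lambda_0(p)$. By symmetry it suffices to invert the linearization of $A_+$. With $\rho=e^{u_++u_-}$ and $a_z=\rho\,\sff(\cdot\,;z)e^{p\cdot z+\nabla_zu_+}$, it reads $\rho^{-1}M\dot u-\dot\Lambda$, where $M=\sum_za_z\nabla_z$. The symmetry of $\sff$ means that $\sff(\theta-\alpha z;z)=\sff(\theta;-z)$, and it gives
\begin{equation}\label{imb}
M^*1=\sum_z\big(a_z(\cdot-\alpha z)-a_z\big)=\rho\,(\Lambda_--\Lambda_++A_--A_+)\,.
\end{equation}
The left side has mean zero. This determines $\Lambda_--\Lambda_+$ as a linear function of $A=(A_+,A_-)$, so that $M^*1$ is linear in $A$, with tame coefficients.

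We add $\nabla_{e_i}\chi$ to $a_{e_i}$, for $i=1,\dots,d$, and choose $\chi$ such that the resulting operator $\tilde M=\sum_z\tilde a_z\nabla_z$ satisfies $\tilde M^*1=0$. This is a Poisson equation for $\sum_i\nabla_{e_i}^*\nabla_{e_i}$, whose symbol is $\asymp\omega(k)^2$. By (\ref{dioph}) it is solvable with a loss of $2\tau$ derivatives. Thus $M-\tilde M$ is linear in $A$.

We invert $\tilde M$ on functions of mean zero by looking at its Fourier matrix. The diagonal entry at $k$ has real part at most $-c\,\omega(k)^2$, because the means of the $\tilde a_z$ are those of the $a_z$. The entry leading from $k''$ to $k'=k''+k$, $k\ne0$, is $s_k({}^t\alpha k'')$, where
$$
s_k(\xi)=\sum_z\widehat{\tilde a_z}(k)\,\big(e^{2\pi i\xi\cdot z}-1\big)\,.
$$
This periodic function has Lipschitz constant $\ell_k=2\pi\sum_z|z||\widehat{\tilde a_z}(k)|$. It vanishes at $\xi=0$ and, since $\tilde M^*1=0$, at $\xi=-{}^t\alpha k$. As $\max\{\omega(k'),\omega(k'')\}\ge\omega(k)/2$, we obtain
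$$
|s_k({}^t\alpha k'')|\le\ell_k\min\{\omega(k'),\omega(k'')\}\le C|k|^\tau\ell_k\;\omega(k')\,\omega(k'')\,.
$$
Hence the off-diagonal part of $\omega^{-1}\tilde M\omega^{-1}$ is dominated by convolution with $C|k|^\tau\ell_k$, $k\neq0$. This sequence is small in $\ell^1$ near the base point, where the $a_z$ are constant. In the norms $\|u\|_s=\sum_k(1+|k|)^s|\hat u(k)|$ a Neumann series now gives
$$
\|\tilde M^{-1}\phi\|_s\le C_s\Big(\|\phi\|_{s+2\tau}+\|\phi\|_{2\tau}\sum_z|z|\,\|\tilde a_z\|_{s+2\tau}\Big)\,.
$$
So $\tilde M^{-1}$ is a tame family of inverses, and therefore smooth tame. Given a right hand side $\phi$, we put $\dot\Lambda=-\int\rho\phi/\int\rho$ and $\dot u=\tilde M^{-1}\rho(\phi+\dot\Lambda)$. Then $\rho^{-1}M\dot u-\dot\Lambda=\phi+\rho^{-1}(M-\tilde M)\dot u$, which has the required form.

We obtain local solutions $\psi_{\pm p}=e^{u_\pm}$, and $\Lambda_+=\Lambda_-$ by (\ref{imb}). Positive continuous solutions of (\ref{eigen}) are unique up to a factor. In fact, evaluating at the extrema of the quotient of two solutions shows that the eigenvalues agree, and that the set of maxima is invariant under the minimal translations by $\alpha\ZZ^d$. After normalization the local solutions therefore patch together.
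\qed

\subsection{Calculation of the leading asymptotics}

For small $|\ve|$ the function $\Lambda$ is $C^2$-close to $\Lambda_0$. So $\{\Lambda\le1\}$ is a symmetric convex body with smooth, positively curved boundary. We let $F$ be its support function. Given $v\in S^{d-1}$, we choose $p$ with $\Lambda(p)=1$ such that $b:=\nabla\Lambda(p)$ points in the direction of $v$, and put $\Sigma=(\log\Lambda)''(p)>0$. We abbreviate $\psi_p(x)=\psi_p(\theta+\alpha x)$ and $\rho=\psi_p\psi_{-p}$. By (\ref{eigen}),
$$
P(x,y):=\sff(x,y)\,e^{p\cdot(y-x)}\,\psi_p(y)/\psi_p(x)
$$
is a Markov kernel on $\ZZ^d$. The measure $\rho\asymp1$ is invariant, and the time reversal of $P$ is the kernel belonging to $-p$. With $k_n(x,y):=P^n(x,y)/\rho(y)$ we have
\begin{equation}\label{doob}
\cG(x,y)=e^{-p\cdot(y-x)}\,\psi_p(x)\,\psi_{-p}(y)\sum_{n\ge0}k_n(x,y)\,.
\end{equation}

\begin{lemma}\label{llt}
Let $\gamma_\Sigma$ be the centred Gaussian density with covariance $\Sigma$, and $\xi=(y-x-nb)/\sqrt n$. Then $n^{d/2}k_n(x,y)\le Ce^{-c|\xi|}$, and $n^{d/2}k_n(x,y)-\gamma_\Sigma(\xi)\to0$, as $n\to\infty$, uniformly in $x,y,\theta,v$.
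\end{lemma}

\proof
For small real $q$, equation (\ref{eigen}) at $p+q$ gives $\sum_yP^n(x,y)e^{q\cdot(y-x)}=(1+O(|q|))\Lambda(p+q)^n$. Taking $q$ of order $n^{-1/2}$ we get the central limit theorem for $\xi$, and the tail bound $Ce^{-c|\xi|}$. The same holds for the reversed chain.

Since $P(x,y)\ge c$, for $|x-y|\le1$, both chains satisfy
\begin{equation}\label{energy}
\|\phi\|_{\ell^2(\rho)}^2-\|P\phi\|_{\ell^2(\rho)}^2\ge c\|\nabla\phi\|_2^2\,,
\end{equation}
with the lattice gradient $\nabla$. Nash's inequality then yields $k_n\le Cn^{-d/2}$. We write
\begin{equation}\label{CK}
k_n(x,y)=\sum_zk_j(x,z)\,\rho(z)\,k_{n-j}(z,y)\,.
\end{equation}
Taking $j=\lfloor n/2\rfloor$, and using the tail bound for one factor and the uniform bound for the other, we get the first assertion.

For the second we argue along an arbitrary sequence with $n\to\infty$, and may assume that $v$ and $\xi$ converge. Summing (\ref{energy}) over time we find some $j\in[n/3,2n/3]$ such that $\|\nabla k_j(x,\cdot)\|_2^2$ and $\|\nabla k_{n-j}(\cdot,y)\|_2^2$ are both at most $Cn^{-d/2-1}$. We may assume that $j/n$ converges. We centre both factors in (\ref{CK}) at $x+jb$, rescale space by $\sqrt n$, and multiply by $n^{d/2}$. The interpolated functions are bounded in $H^1(\RR^d)$ and decay exponentially. So they are relatively compact in $L^2(\RR^d)$. The rescaled $\rho$ converges weakly to its mean $1$, by unique ergodicity. Hence the central limit theorems identify the $L^2$-limits as Gaussian densities, and (\ref{CK}) converges to their convolution.
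\qed

\noindent{\sc Proof of Theorem~\ref{qp}:} Let $v=(y-x)/|y-x|$, so that $y-x=tb$ and $p\cdot(y-x)=F(y-x)$. By Lemma~\ref{llt} and dominated convergence,
$$
\sum_nk_n(x,y)=(1+o(1))\,t^{-\frac{d-1}2}\int_\RR\gamma_\Sigma(sb)\,ds=\frac{(1+o(1))\,|b|^{\frac{d-3}2}}{(2\pi|y-x|)^{\frac{d-1}2}\sqrt{\det\Lambda''(p)^\perp}}\,,
$$
where $\Lambda''(p)^\perp$ is the Hessian restricted to $b^\perp$. We insert this into (\ref{doob}) and use (\ref{green}) and (\ref{renewal}). The theorem follows with
$$
\Psi(v,\theta)^2=e^{r_0}\,g(\theta)\,\psi_p(\theta)^2\,(2\pi)^{-\frac{d-1}2}\,|b|^{\frac{d-3}2}\,\big(\det\Lambda''(p)^\perp\big)^{-1/2}\,.
$$
\qed

\section{Hyperbolic graphs}\label{s7}

Part (i) of Theorem~\ref{hyperb} is the analogue of Ancona's inequality \cite{An}, and our induction over scales follows Gou\"ezel \cite{Go}. The additional difficulty is that $\sff$ has infinite range. It is overcome by (\ref{fbd}).

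By (\ref{green}) and (\ref{renewal}) it suffices to prove both statements for $\cG$. A \emph{chain} is a finite sequence of vertices, weighted by the product of $\sff$ over its jumps. Let $\PP_{xy}$ be the normalized weight on the chains from $x$ to $y$. It has the Markov property, and the expected number of visits to $z$ is $\cG(x,z)\cG(z,y)/\cG(x,y)$. Since $\sff\ge c$ on the edges, moving an argument of $\cG$ by a bounded distance changes $\cG$ by a bounded factor. Moreover, $c^{1+\vr(x,y)}\le\cG(x,y)\le Ce^{-c\vr(x,y)}$.

We use two standard geometric facts; see \cite[Chapter~III.H]{BH}. First, a path which avoids a ball of radius $r$ centred on a geodesic between its end points has length at least $ce^{cr}$. Secondly, let $s\mapsto\gamma_s$ be a geodesic, and let $t(u)$ be the parameter of a point of $\gamma$ nearest to $u$. If $t(v)\ge t(u)+C$, then every geodesic from $u$ to $v$ passes within distance $C$ of each $\gamma_s$ with $t(u)\le s\le t(v)$.

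\begin{lemma}\label{avoid}
Let $z$ lie within distance $C$ of a geodesic from $x$ to $y$, and let $\vr(x,y)\le100r$. Then the $\PP_{xy}$-probability that the chain avoids the ball $B(z,r)$ is at most $Ce^{-cr}$.
\end{lemma}

\proof
By (\ref{fbd}) and Corollary~\ref{cor}(iii), the expected number of jumps longer than $r/2$ is at most $Ce^{-cr}(G^3)_{xy}/G(x,y)\le Cr^2e^{-cr}$. A chain without such jumps which avoids $B(z,r)$ can be interpolated by a path avoiding $B(z,r/2)$. So it has at least $ce^{cr}/r$ jumps. Since $\|\sff\|\le1-c$, the total weight of these chains is doubly exponentially small in $r$, whereas $\cG(x,y)\ge c^{1+100r}$.
\qed

\noindent{\sc Proof of Theorem~\ref{hyperb}:} (i) One inequality is Corollary~\ref{cor}(i). For the other, let $x=\gamma_{-a}$, $z=\gamma_0$, $y=\gamma_b$. Let $X_i$ be the ball of radius $2^{-i}a/10$ about $\gamma_{-2^{-i}a}$, and $Y_j$ the ball of radius $2^{-j}b/10$ about $\gamma_{2^{-j}b}$, where parameters are rounded to integers. We put
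$$
A_{ij}:=\max_{x'\in X_i,\,y'\in Y_j}\frac{\cG(x',y')}{\cG(x',z)\,\cG(z,y')}\,.
$$
Suppose that $\ell:=2^{-j}b\ge2^{-i}a$ and that $\ell$ is large. By Lemma~\ref{avoid}, the chain from $x'\in X_i$ to $y'\in Y_j$ visits $Y_{j+1}$, except with probability $Ce^{-c\ell}$. Let $\cG'(u,y')$ be the weight of the chains from $u$ to $y'$ which do not return to $Y_{j+1}$. Decomposing at the last visit we get
\begin{align*}
(1-Ce^{-c\ell})\,\cG(x',y')&\le\sum_{u\in Y_{j+1}}\cG(x',u)\,\cG'(u,y')\\
&\le A_{i,j+1}\,\cG(x',z)\sum_{u\in Y_{j+1}}\cG(z,u)\,\cG'(u,y')\;\le\;A_{i,j+1}\,\cG(x',z)\,\cG(z,y')\,.
\end{align*}
Thus $A_{ij}\le(1-Ce^{-c\ell})^{-1}A_{i,j+1}$. If $2^{-i}a$ is the larger scale, we increase $i$ in the same way. We iterate until both scales are bounded, where $A_{ij}\le C$. The product of the factors is bounded, so $A_{00}\le C$.

\smallskip

(ii) We may assume that $n$ is large. Let $\gamma:[0,n]\to V$ be a shortest geodesic from $[x,x']$ to $[y,y']$. Then $t(x),t(x')\le C$ and $t(y),t(y')\ge n-C$. By (i),
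\begin{equation}\label{anc}
\cG(u,v)\asymp\cG(u,\gamma_s)\,\cG(\gamma_s,v)\,,\qquad\text{if }\;t(u)\le s\le t(v)\;\text{ and }\;t(v)-t(u)\ge C\,.
\end{equation}

We first bound the overshoot of a chain. Under $\PP_{uz}$ the expected time spent in $B(z,r)$ is at most $C(1+r)$, by the Markov property at the first entrance and Corollary~\ref{cor}(iii). Hence $\sum_v\cG(u,v)\cG(v,z)e^{-c\vr(v,z)}\le C\cG(u,z)$. If $t(v)\le s$, $t(v')\ge s'=s+j$ and $j\ge C$, then (\ref{fbd}) and (\ref{anc}) give
$$
\sff(v,v')\le Ce^{-c(\vr(v,\gamma_s)+j+\vr(\gamma_{s'},v'))}\,\cG(v,\gamma_s)\,\cG(\gamma_s,\gamma_{s'})\,\cG(\gamma_{s'},v')\,.
$$
We sum over $v,v'$ and use Corollary~\ref{cor}(i). For any two end points, this shows that
\begin{equation}\label{over}
\PP\big(\text{the chain jumps from }\{t\le s\}\text{ to }\{t\ge s+j\}\big)\le Ce^{-cj}\,.
\end{equation}

Let $\phi$ be the multiple of $\cG(\cdot,y)/\cG(\cdot,y')$ which equals $1$ at $\gamma_m$, where $m=\lfloor n/2\rfloor$. By (\ref{anc}), $\phi\asymp1$ on $\{t\le m\}$. Let $o_k$ be the oscillation of $\phi$ on $\{t\le k\}$. Given $u$ with $t(u)\le k\le m-M$, we run the chain under $\PP_{uy'}$ until it first hits $\{\gamma_k\}\cup\{t>k+M\}$, and call its position $Z$. Both $y$ and $y'$ belong to this set. So $\phi(u)$ is the expectation of $\phi(Z)$, and weighting with $\phi(Z)/\phi(u)$ gives the law of $Z$ under $\PP_{uy}$.

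By (\ref{anc}) the chain visits $\gamma_k$ with probability at least $2c_2$, for some constant $c_2>0$. Starting from a point $v$ with $t(v)>k+M$, it visits $\gamma_k$ with probability at most
$$
C\,\frac{\cG(v,\gamma_k)\,\cG(\gamma_k,y')}{\cG(v,y')}\le C\,\cG(\gamma_k,\gamma_{k+M})^2\le Ce^{-cM}\,.
$$
We fix $M$ so large that this is at most $c_2$. Then $Z=\gamma_k$ with probability at least $c_2$. Together with (\ref{over}), used under both $\PP_{uy'}$ and $\PP_{uy}$, this gives, whenever $k+M+j\le m$,
$$
o_k\le(1-c_2)\,o_{k+M+j}+C\sum_{j<i\le m-k-M}e^{-ci}\,o_{k+M+i}+Ce^{-c(m-k)}\,.
$$
We fix first a large $j$ and then a small $\eta>0$ such that $(1-c_2)e^{\eta(M+j)}+C\sum_{i>j}e^{-ci+\eta(M+i)}\le1-c_2/2$. Since $o_k\le C$, for $k\le m$, downward induction yields $o_k\le Ce^{-\eta(m-k)}$. Hence $\phi(x)/\phi(x')=1+O(e^{-\eta m})$, which is the assertion.
\qed

\appendix

\section{Applicability of two results by Bauerschmidt and Dagallier}\label{sA}

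Here we justify Example~\ref{ex}. For ferromagnetic Ising models on a finite set, \cite[Theorem~1.1]{BD1} bounds the logarithmic Sobolev constant, uniformly in the external fields. The bound involves only the operator norm of $(J_{xy})$ and the zero field susceptibilities at the couplings $sJ_{xy}$, $0\le s\le1$. The norm is at most $\sup_x\sum_yJ_{xy}$, and these susceptibilities are at most $\chi$ by Griffiths' inequality. On $\ZZ^d$ with $\sup J_{xy}<J_c$, the susceptibility is bounded uniformly in the volume by Griffiths' inequality and \cite{ABF}.

For the $\varphi^4$ model, let $\chi_t$ be the operator norm of the two-point matrix after $\sum_x\sigma_x^2/(2t)$ has been added to $E$. By \cite[Theorem~2.1]{BD2} and the remark following it, the logarithmic Sobolev constant is at most a fixed multiple of
$$
\int_0^\infty\exp\Big(-2\int_0^t\big(s^{-1}-s^{-2}\chi_s\big)\,ds\Big)\,dt\,.
$$
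As in \cite[Section~3]{BD2}, we have $\chi_s\le(s^{-1}-C)^{-1}$ for small $s$, by the Brascamp-Lieb inequality, and $\chi_s\le\chi$ for all $s$, by Griffiths' inequality. So the integrand is at most $C(1+t)^{-2}$.

It remains to check the moment condition in (R). Given the other spins, $\sigma_x$ has a density proportional to $e^{-gs^4-\nu s^2+\ell s}$, where $\nu$ is bounded and $\ell=\sum_yJ_{xy}\sigma_y$. Hence the conditional expectation of $\exp|\sigma_x|^{5/2}$ is at most $Ce^{C|\ell|}$. The function $\ell$ is centred and has a bounded Lipschitz constant, so $\mu(e^{C|\ell|})\le C$ by the logarithmic Sobolev inequality and Herbst's argument. Since $|D_x''(s)|\le C(1+s^2)$, the condition holds for large $K$.

\end{document}
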